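\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\tr}{tr}

\title{Smooth shifted primes and the popular values of the Euler function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that there are $x^{1-o(1)}$ primes $p\le x$ for which $p-1$ has no prime factor above $\exp(C\sqrt{\log x}\,(\log\log x)^2)$. We deduce that the most popular value of the Euler function on $[1,x]$ is taken $x^{1-(\log\log x)^{-1+o(1)}}$ times, so that the upper bound of Pomerance is close to the truth. The main step is a mean square estimate for bilinear sums which saves $\exp(c\sqrt{\log x}/\log\log x)$.
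\end{abstract}
\maketitle

\section{Introduction}
Let $\phi(n)$ be the order and $\lambda(n)$ the exponent of the group $(\Z/n\Z)^*$. For square-free $n$ we have
$$
\phi(n)=\prod_{p|n}(p-1),\qquad \lambda(n)=\mathrm{lcm}\{p-1:\ p|n\},
$$
so the multiplicative structure of both functions is inherited from the shifted primes $p-1$. Luca and Pomerance \cite{LP} and Kim \cite{K} estimated the average of $\tau(\phi(n))$ in this way. That average is dominated by rare $n$ for which $\phi(n)$ has an unusual factorization, and the input is the distribution of primes in arithmetic progressions. The oldest question on unusual factorizations of $\phi(n)$ concerns
$$
N(x):=\max_m\#\{n\le x:\ \phi(n)=m\},
$$
and it requires primes with $p-1$ in a much thinner set. Write $P^+(n)$ for the largest prime factor of $n$, and put
$$
\pi(x,y):=\#\{p\le x:\ P^+(p-1)\le y\},\qquad u:=\frac{\log x}{\log y}.
$$

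Erd\H{o}s \cite{E} used a lower bound for $\pi(x,y)$ to prove $N(x)>x^c$, and conjectured that $N(x)=x^{1-o(1)}$. Pomerance \cite{P} proved that
$$
N(x)\le x^{1-(1+o(1))\log_3x/\log_2x},
$$
where $\log_j$ is the $j$-fold logarithm, and conjectured that equality holds. Baker and Harman \cite{BH} obtained $\pi(x,y)=x^{1-o(1)}$ for $y=x^{0.2961}$, and Lichtman \cite{Li} for $y=x^{0.2844}$. In 2026, OpenAI \cite{O1,O2} treated every fixed $u$ and so proved the conjecture of Erd\H{o}s. Granville \cite{G} reports that a direct quantification of \cite{O2} would allow $u$ to grow like $\log_3x/\log_4x$.

In this paper we allow $u$ to be as large as $(\log x)^{1/2-o(1)}$.

\begin{theorem}
There is an absolute constant $C$ such that, for all large $x$ and for
$$
\exp\left(C\sqrt{\log x}\,(\log_2x)^2\right)\le y\le x,
$$
we have
$$
\pi(x,y)\ge x\exp\left(-Cu(\log_2x)^2\right).
$$
\end{theorem}

Up to powers of $\log_2x$ in $u$, this is the range on which Pomerance's conjecture depends. It gives the following.

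\begin{theorem}
There is an absolute constant $C$ such that, for all large $x$, there are at least
$$
x^{1-C(\log_3x)^4/\log_2x}
$$
square-free $n\le x$ whose groups $(\Z/n\Z)^*$ are all isomorphic. In particular, $\phi$ and $\lambda$ are constant on these $n$.
\end{theorem}

Pollack \cite{Po} proved that $x^{1-(1+o(1))\log_3x/\log_2x}$ is also an upper bound for the number of $n\le x$ with $\phi(n)$ a square. Combining the two upper bounds with Theorem 1.2, we obtain:

\begin{corr}
As $x\to\infty$, both $N(x)$ and $\#\{n\le x:\ \phi(n)\text{ is a square}\}$ are of the form
$$
x^{1-(\log_2x)^{-1+o(1)}}.
$$
\end{corr}

We do not prove Pomerance's conjecture itself: our exponent has $C(\log_3x)^4$ where he predicts $\log_3x$. The remaining gap is discussed in Section 5.

The heart of the proof is the mean square estimate in Lemma 2.7. Its framework is the determinant method of \cite{O2} (see also \cite{O1} and Hughes \cite{Hu}). From there we take the dilation which turns a mean square into a graph on $\Z^2$, the comparison with a major arc kernel, and the replacement of divisibility conditions by independent random lines inside a trace. Dilations and traces were used earlier by Tao \cite{Ta} and by Helfgott and Radziwi\l\l\ \cite{HR}. In \cite{Hu} the method saves any fixed power of $\log x$. Our larger saving comes from two changes. First, we dilate by the divisors of a primorial which can be as large as a power of $x$. Such sets are familiar from the work of G\'al \cite{Gal} on GCD sums. Second, each vertex carries just one large prime. This makes the graph a random principal submatrix of a fixed matrix, and its norm can be bounded in the manner of Rudelson and Vershynin \cite{RV} and Tropp \cite{T1}.

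No result of \cite{O1,O2,Hu} is assumed. The one recent result that we use is the following theorem of OpenAI \cite[Theorem 1.1]{O3}, which is a preprint accompanied by a Lean formalization:
\begin{equation}\label{qrh}
\text{no Dirichlet $L$-function, $\zeta(s)$ included, has a zero with }\Re s>7/8.
\end{equation}

Throughout, $x$ is large, $L=\log x$, and $p,q,\varpi$ are primes. We write $e(\theta)=e^{2\pi i\theta}$, and $\tau$, $\tau_3$ are the usual divisor functions. For a matrix, $\|\cdot\|$ is the operator norm, and for a vector it is the Euclidean norm. Implied constants are absolute unless a dependence is shown.

\section{Lemmas}
We first record what we need from \eqref{qrh}.

\begin{lemma}
Let $\chi$ be a character modulo $d$, let $\chi_0$ be the principal one, and let $T\ge2$, $t\in\mathbb R$, $r\in\Z$. Then
\begin{equation}\label{primes}
\sum_{p\le T}\chi(p)p^{-it}=1_{\chi=\chi_0}\int_2^T\frac{\xi^{-it}}{\log \xi}\,d\xi+O\left(T^{9/10}\log(d(|t|+2))\right),
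\end{equation}
and
\begin{equation}\label{mobius}
\sum_{n\le T,\ n\equiv r\bmod d}\mu(n)\ll dT^{9/10}.
\end{equation}
\end{lemma}
\begin{proof}
In $\Re s\ge0.88$, \eqref{qrh} gives the standard bounds $(L'/L)(s,\chi)+1_{\chi=\chi_0}/(s-1)\ll\log(d(|s|+2))$ and $1/L(s,\chi)\ll_\epsilon(d(|s|+2))^\epsilon$. Both estimates follow by Perron's formula. In \eqref{mobius} one first removes the factor $(r,d)$ from $n$ and then uses characters modulo $d$.
\end{proof}

Fix a sufficiently small absolute constant $\eta>0$, and put
$$
B=\exp(\eta\sqrt L),\qquad Y=B^{400},\qquad H=\lfloor YB^{-8}\rfloor,\qquad K=\lceil\log B\rceil.
$$
Let $\cP$ be the set of primes in $(Y,2Y]$. Let $z_0\le z\le\eta^2L/9$, where $z_0$ is a large absolute constant, and put
$$
W=\prod_{2<\varpi\le z}\varpi,\qquad \Gamma=\prod_{\varpi|W}\left(1+\varpi^{-1/2}\right).
$$
Then $W\le x^{\eta^2}$, $\Gamma\le e^{3\sqrt z}\le B$ and $Y^K=x^{O(\eta^2)}$. Since $\sum_{\varpi\le z}\varpi^{-1/2}\sim2\sqrt z/\log z$, Rankin's method with exponent $1/\log z$ gives
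\begin{equation}\label{rankin}
\sum_{d|W,\ d>\exp(6\sqrt z)}d^{-1/2}\le\exp\Big(-\frac{6\sqrt z}{\log z}+e\sum_{\varpi\le z}\varpi^{-1/2}\Big)\le1.
\end{equation}

Let $\cD$ be a nonempty set of divisors of $W$ lying in an interval $(\Delta,2\Delta]$. For $D,D'\in\cD$ we write, throughout this section,
$$
E=(D,D'),\qquad a=D'/E,\qquad b=D/E.
$$
Thus $1/2<a/b<2$ and $(a,D)=1$. We call $D,D'$ \emph{close} if $ab\le B^2$, and in that case $a,b\le2B$. For fixed $D$, the divisor $ab$ of $W$ determines $D'$. Hence, by \eqref{rankin},
\begin{equation}\label{gcd}
\#\{D'\text{ close to }D\}\le B^2,\qquad\sum_{D'\in\cD}\frac1a\ll\Gamma,\qquad\sum_{D'\text{ not close to }D}\frac1a\ll1.
\end{equation}

Let $M,N\ge x^{1/100}$, and suppose that $X:=MN$ lies in $[x/400,x]$. Let $\alpha,\beta$ be real sequences supported on $(M,2M]$ and $(N,2N]$, with $|\alpha|,|\beta|\le\tau$. We put $f=\alpha*\beta$ and assume that
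\begin{equation}\label{hyp}
\Big|\sum_{n\le T,\ n\equiv r\bmod d}f(n)\Big|\le\frac XY\qquad\text{for all }T,\ r\text{ and all }d\le Y.
\end{equation}
By symmetry we may suppose that $M\le N$.

We shall study the equation
\begin{equation}\label{eq}
qb(n_1-1)-pa(n_2-1)=t\qquad(p,q\in\cP).
\end{equation}
Shiu's theorem \cite{S} gives, for $d\le X^{1/2}$,
\begin{equation}\label{shiu}
\sum_{n\le4X,\ n\equiv r\bmod d}\tau(n)^{10}\ll\frac Xd\big(\tau((r,d))L\big)^{O(1)}.
\end{equation}
If $p\ne q$, then \eqref{eq} puts $n_1$ in one class modulo $pa$ and $n_2$ in one class modulo $qb$, and each determines the other. By Cauchy's inequality, for fixed $p\neq q$, $D$, $D'$ and $t$,
\begin{equation}\label{second}
\sum_{n_1,n_2\le4X\text{ satisfying \eqref{eq}}}\tau(n_1)^5\tau(n_2)^5\ll\frac XYL^{O(1)}.
\end{equation}

We compare the condition $t=0$ with a major arc kernel. Let $\cF$ be the set of reduced fractions in $[0,1)$ with denominator at most $B^4$. For $t\in\Z$ put
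$$
w(t)=\frac1H\max\Big(0,1-\frac{|t|}H\Big)\sum_{\vartheta\in\cF}e(\vartheta t),\qquad \kappa(t)=1_{t=0}-w(t).
$$
These functions are real, even, and supported on $|t|<H$. We have
\begin{equation}\label{w}
|w(t)|\ll B^{16}/Y,\qquad\sum_t|w(t)|\le B^8.
\end{equation}
Moreover $w(t)=\int_0^1\widehat w(\theta)e(\theta t)\,d\theta$, where
$$
\widehat w(\theta)=\sum_{\vartheta\in\cF}\Phi(\theta-\vartheta),\qquad\Phi(\theta)=\Big(\frac{\sin\pi H\theta}{H\sin\pi\theta}\Big)^2.
$$
The points of $\cF$ are $B^{-8}$-spaced modulo $1$, so those other than the nearest one to $\theta$ contribute $O(B^{24}/H^2)$. Therefore $\widehat w\ll1$, and
\begin{equation}\label{major}
1-\widehat w(\theta)\ll B^{-8}\quad\text{if $\theta$ is within $B^4/Y$ of $\cF$ modulo $1$.}
\end{equation}

\begin{lemma}
Let $D,D'$ be close, and let $t$ be defined by \eqref{eq}. Then
$$
\sum_{p\ne q}\sum_{n_1,n_2}f(n_1)f(n_2)w(t)\ll XYB^{-2}L^{O(1)}.
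$$
\end{lemma}
\begin{proof}
If $p=q$ and $w(t)\ne0$, then $t=0$, because $p|t$ and $H<Y$. By \eqref{w}, adding these terms changes the sum by $O(XB^{16}L^{O(1)})$. The completed sum is
$$
\int_0^1\widehat w(\theta)S(b\theta)\overline{S(a\theta)}\,d\theta,\qquad S(\theta):=\sum_{p\in\cP}\sum_nf(n)e(\theta p(n-1)).
$$
We have $\int_0^1|S|^2\ll XYL^{O(1)}$, $|\cF|\le B^8$, and $\Phi(\theta)\ll B^{-10}$ for $B^5/H\le|\theta|\le1/2$. Since $a,b\le2B$, it is enough to show that
$$
\int_{|\theta|\le B^{15}/Y}|S(j/d+\theta)|^2d\theta\ll XYB^{-10}\qquad(d\le B^4,\ j\in\Z).
$$

Split $p$ into classes $p_0$ modulo $d$, and remove $e(-\theta p)$ by partial summation. By Minkowski's inequality this costs a factor $O(B^{38})$. It remains to show that
$$
I:=\int_{|\theta|\le B^{15}/Y}\Big|\sum_\nu c_\nu e(\theta\nu)\Big|^2d\theta\ll XYB^{-48},
$$
where $\sum c_\nu\nu^{-it}=P(t)F(t)$ and, for some $Y'\le2Y$,
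$$
P(t)=\sum_{\substack{Y<p\le Y'\\p\equiv p_0\bmod d}}p^{-it},\qquad F(t)=\sum_nf(n)e(jp_0n/d)n^{-it}.
$$
Put $h=Y/(2B^{15})$ and $C(\xi)=\sum_{\nu\le\xi}c_\nu$. Gallagher's lemma \cite[Lemma 1]{Ga} gives $I\ll h^{-2}\int|C(\xi+h)-C(\xi)|^2d\xi$, where only $\xi\asymp XY$ contribute. As in \cite{SV}, compare both $C(\xi+h)$ and $C(\xi)$ with $C(\xi+h')$ and average over $2h\le h'\le3h$. After a change of variables this gives
$$
I\ll h^{-2}\int|C(\xi e^\omega)-C(\xi)|^2d\xi
$$
for some $\omega\asymp h/(XY)$. By Plancherel's theorem in the variable $\log\xi$,
$$
I\ll\frac1{XY}\int_{-\infty}^\infty\frac{|P(t)F(t)|^2}{1+(t/T)^2}\,dt,\qquad T=XB^{15}.
$$

For $|t|\le B^{40}$, \eqref{hyp} and partial summation give $F(t)\ll B^{44}X/Y$. This range contributes $O(XB^{128}/Y)$. For $|t|>B^{40}$, \eqref{primes} gives $P(t)\ll YB^{-40}\log(x+|t|)$. The mean value theorem gives $\int_{-T'}^{T'}|F|^2\ll T'XL^{O(1)}$ for $T'\ge X$, so this range contributes $O(XYB^{-65}L^{O(1)})$.
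\end{proof}

We now introduce the matrices which describe the kernel $\kappa$ locally. Let $\fB\subset\mathbb R^2$ be a parallelogram centered at $0$, of area $\asymp Y\Delta$. Let $g=(g_1,g_2)\in\Z^2$ satisfy $\gcd(g_1,g_2,W)=1$. For $D|W$ the lattice
$$
\cL_D=\{P\in\Z^2:\ g\cdot P\equiv0\bmod D\}
$$
has index $D$. We call $D\in\cD$ \emph{admissible} if $\cL_D$ has no nonzero point in $(B^{30}/Y)\fB$. Put
$$
\cV=\{(P,D,q):\ D\text{ admissible},\ P\in\cL_D\cap\fB,\ q\in\cP,\ P\not\equiv0\bmod q\}.
$$
The \emph{local matrix} $\bA=\bA(\fB,g)$ is indexed by $\cV$. Its entry at $(P,D,q)$, $(Q,D',p)$ is
\begin{equation}\label{entry}
\kappa\left(\frac{\det(P,Q)}E-qb+pa\right)\quad\text{if $p\ne q$ and $D,D'$ are close,}
\end{equation}
and $0$ otherwise. The argument of $\kappa$ is an integer because $P,Q\in\cL_E$. The matrix is real and symmetric, and it depends on $g$ only modulo $W$. For a line $\ell$ through $0$ in $\mathbb F_q^2$, the \emph{block} $(q,\ell)$ consists of the $(P,D,q)\in\cV$ with $P\bmod q\in\ell$. The blocks partition $\cV$. We write $\Pi_{q,\ell}$ for the coordinate projection onto a block.

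\begin{lemma}
We have $|\cV|\ll|\cD|Y^2$, and the absolute values of the entries in any row of $\bA$ add up to at most $Y^2$. Moreover,
\begin{equation}\label{n1}
\|\bA\|\ll Y,
\end{equation}
and for all blocks,
\begin{equation}\label{n2}
\|\bA\Pi_{q,\ell}\|^2\ll Y\Gamma,\qquad\|\Pi_{p,\ell'}\bA\Pi_{q,\ell}\|\ll1.
\end{equation}
\end{lemma}

We use the following consequence of Minkowski's second theorem. Suppose that a lattice of index $R$ in $\Z^2$ has no nonzero point in $\rho\fB$, where $\rho\le1$. Then it has a basis in which its points in $2\fB$ have coordinates $|i|\le U_1$, $|j|\le U_2$, with
\begin{equation}\label{mink}
U_2\le U_1\ll1/\rho,\qquad U_1U_2\ll Y\Delta/R.
\end{equation}
In particular, each coset has $O(Y\Delta/R+1/\rho)$ points in $\fB$. Thus $|\cL_D\cap\fB|\ll Y$ for admissible $D$, which gives the bound for $|\cV|$.

\begin{proof}[Proof of \eqref{n1}]
Deleting the entries with $p=q$ at most doubles a norm, so we may ignore the condition $p\ne q$. Fix close admissible $D,D'$. For vectors $F(P,q)$ and $G(Q,p)$, the corresponding bilinear form is
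$$
\int_0^1(1-\widehat w(\theta))\sum_{P,Q}e\Big(\frac{\theta\det(P,Q)}E\Big)\sum_qF(P,q)e(-\theta qb)\sum_pG(Q,p)e(\theta pa)\,d\theta.
$$
By Cauchy's inequality and Parseval's identity, its norm is at most $\sup_\theta|1-\widehat w(\theta)|\,\sigma(\theta)$, where $\sigma(\theta)$ is the norm of the matrix $e(\theta\det(P,Q)/E)$ indexed by $\cL_E\cap\fB$.

Since $b\cL_E\subseteq\cL_D$, we can apply \eqref{mink} to $\cL_E$, with $U_1\ll YB^{-29}$ and $U_1U_2\ll YB$. In these coordinates $\det(P,Q)/E=\pm(ij'-ji')$. Our matrix is therefore a submatrix of a tensor product, and $\sigma(\theta)$ is at most the squared norm of $(e(\theta ij))_{|i|\le U_1,|j|\le U_2}$.

Choose a reduced fraction $c/d$ with $d\le YB^{-4}$ and $|\theta-c/d|\le B^4/(dY)$. If $d\le B^4$, we use \eqref{major} and the trivial bound $\sigma(\theta)\ll YB$. Otherwise Vinogradov's bilinear estimate (see \cite[Chapter 13]{IK}) gives
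$$
\sigma(\theta)\ll(U_1U_2/d+U_1+U_2+d)L\ll YB^{-3}L.
$$
In both cases the norm of the form is $O(YB^{-3}L)$. Each $D$ is close to at most $B^2$ values of $D'$, and \eqref{n1} follows.
\end{proof}

\begin{proof}[Proof of \eqref{n2} and of the bound for the rows]
Write $\bA=\bA_0-\bA_1$ according to $\kappa=1_{t=0}-w$. Then $\bA_0$ is the adjacency matrix of a graph whose edges satisfy
$$
\det(P,Q)=qD-pD'.
$$
Fix $(P,D,q)$ and $D'$. A neighbor $(Q,D',p)$ is determined by $Q$, and $\det(P,Q)\equiv qD\bmod a$. As $qD$ is a unit modulo $a$, such $Q$ lie in one coset of a sublattice of index $a$ in $\cL_{D'}$. There are $O(Y/a+YB^{-30})=O(Y/a)$ of them. By \eqref{gcd}, every vertex has $O(Y\Gamma)$ neighbors.

We claim that a vertex $(Q,D',p)$ has at most one neighbor in each block $(q,\ell)$. Let $(P_1,D_1,q)$ and $(P_2,D_2,q)$ be two such neighbors. Then
$$
\det(P_1,Q)\equiv\det(P_2,Q)\equiv-pD'\not\equiv0\bmod q.
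$$
Both points lie on $\ell$, so $P_1\equiv P_2\bmod q$. Put $a_i=D'/(D_i,D')$, so that $a_iP_i\in\cL_{D'}$. Since $q\nmid D'$, the vector $a_1a_2(P_1-P_2)/q$ belongs to $\cL_{D'}$. It also lies in $(8B^2/Y)\fB$, and so it vanishes by admissibility. Hence $P_1=P_2$, and then $D_1=D_2$. This proves the claim.

For $\bA_1$ we use \eqref{w}. Summing first over $p$ and then over $Q$ and $D'$, we see that the absolute sum of a row is $O(B^8\cdot Y\cdot B^2)=O(YB^{10})$. A block contains $O(YB^{-30})$ vertices with a given $D$, since these lie in a sublattice of index $q$ in $\cL_D$. So the part of a row inside one block has absolute sum $O(B^2\cdot YB^{-30}\cdot B^{16}/Y)=O(B^{-12})$.

The bound for the rows of $\bA$ is now clear. By Schur's test, the squared norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum. Applying this to $\bA_0$ and $\bA_1$ separately gives \eqref{n2}.
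\end{proof}

Choosing one line for each $q$ leaves a graph whose degrees are typically $O(\Gamma)$. The next lemma shows that, once the major arcs are subtracted, its norm is at most about $\Gamma^{1/2}$.

\begin{lemma}
For each $q\in\cP$, choose $\ell_q$ uniformly and independently from the $q+1$ lines through $0$ in $\mathbb F_q^2$. Put $\Pi=\sum_q\Pi_{q,\ell_q}$. Then
$$
\E\tr(\Pi\bA\Pi)^{2K}\ll|\cD|Y^2\left(L^3\Gamma^{1/2}\right)^{2K}.
$$
\end{lemma}
\begin{proof}
We use the matrix Chernoff inequality \cite[Theorem 1.1]{T2}. It says that if $S$ is a sum of independent positive semidefinite $n\times n$ matrices of norm at most $R$, then $\mathbf P(\|S\|\ge s)\le n(e\|\E S\|/s)^{s/R}$ for $s\ge\|\E S\|$. Let $\bT$ be a fixed matrix indexed by $\cV$, and take $S=\sum_q\bT\Pi_{q,\ell_q}\bT^*$. Then $\|\E S\|\le\|\bT\|^2/Y$. Since $|\cV|\le x$, we obtain
\begin{equation}\label{chernoff}
\|\bT\Pi\|^2\le e^2Y^{-1}\|\bT\|^2+L^2\max_{q,\ell}\|\bT\Pi_{q,\ell}\|^2
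\end{equation}
with probability at least $1-xe^{-L^2}$.

Apply \eqref{chernoff} to $\bT=\bA$ and to each $\bT=\Pi_{q,\ell}\bA$. By Lemma 2.3 and the symmetry of $\bA$, this gives
$$
\|\Pi\bA\|^2\ll L^2Y\Gamma,\qquad\|\Pi\bA\Pi_{q,\ell}\|^2\ll\Gamma+L^2.
$$
Let $\Pi'$ be an independent copy of $\Pi$. Condition on $\Pi$, and apply \eqref{chernoff} to $\bT=\Pi\bA$ and $\Pi'$. We find that $\|\Pi\bA\Pi'\|^2\ll L^4\Gamma$, outside an event of total probability at most $x^2e^{-L^2}$. On that event we use \eqref{n1} and $Y^{2K}=x^{O(\eta^2)}$. Hence
$$
\left(\E\|\Pi\bA\Pi'\|^{2K}\right)^{1/2K}\ll L^2\Gamma^{1/2}.
$$

Finally, choose a uniformly random subset of $\cP$, and let $J$ be the projection onto the vertices whose prime lies in it. The entries of $\bA$ with $p=q$ vanish, so $\Pi\bA\Pi=4\E_J\,J\Pi\bA\Pi(1-J)$. For fixed $J$, the last matrix has the same distribution as $J\Pi\bA\Pi'(1-J)$. By convexity, $\E\|\Pi\bA\Pi\|^{2K}\le4^{2K}\E\|\Pi\bA\Pi'\|^{2K}$. The trace is at most $|\cV|\,\|\Pi\bA\Pi\|^{2K}$, and the lemma follows.
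\end{proof}

We return to \eqref{eq}, and write $n_1=mn$, $n_2=rs$. An \emph{arithmetic vertex} is a quadruple $(m,s,D,q)$ with $M<m\le2M$, $N<s\le2N$, $D\in\cD$, $q\in\cP$. Its \emph{position} is $P=(qDm,s)$, and its weight is $F(m,s,D,q)=\alpha(m)\beta(s)$. If $(r,n,D',p)$ is another one, with position $Q$, then
$$
\frac{\det(P,Q)}E-qb+pa=qb(mn-1)-pa(rs-1)=t.
$$
Let $\bT$ now denote the matrix with entries \eqref{entry} on the arithmetic vertices. Then
\begin{equation}\label{form}
\langle\bT F,F\rangle=\sum_{D,D'\text{ close}}\ \sum_{p\ne q}\sum_{n_1,n_2}f(n_1)f(n_2)\kappa(t).
\end{equation}
We call $(m,s,D,q)$ \emph{bad} if there is a nonzero $(r_1,r_2)\in\Z^2$ with
\begin{equation}\label{bad}
|r_1|\le B^{31}M,\qquad|qmr_2-sr_1|\le B^{31},
\end{equation}
and \emph{good} otherwise.

\begin{lemma}
The terms of $\langle\bT F,F\rangle$ which involve a bad vertex contribute $O(|\cD|XY)$.
\end{lemma}
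\begin{proof}
In \eqref{bad} we have $r_1\ne0$, and we may take $r_1>0$. Put $j=qmr_2-sr_1$ and $\nu=sr_1$. The number of bad triples $(m,s,q)$ is at most
$$
\sum_{|j|\le B^{31}}\ \sum_{N<\nu\le2B^{31}X}\tau(\nu)\tau_3(\nu+j)\ll XB^{62}L^{O(1)}.
$$
Fix close $D,D'$ and an integer $|t|<H$. We count the $(m,s,q,r,n,p)$ satisfying \eqref{eq} with $p\ne q$ and $(m,s,q)$ bad. Put $t_1=t+qb$, so that $0<t_1\ll YB$. The equation reads
$$
qbmn-pars=t_0,\qquad t_0:=t_1-pa.
$$
If $t_0=0$, then $q$ determines $p$, and \eqref{second} shows that there are $O(XL^{O(1)})$ solutions in all.

Suppose that $t_0\ne0$, and fix a bad triple together with $(r_1,r_2)$. The integer $i=bnr_1-parr_2$ satisfies
$$
t_0r_1=iqm+jpar,
$$
and hence $i\ll B^{32}$. If $j=0$, then $i$ determines $t_0$, and so $p$. If $j\ne0$, we use the fact that $p$ divides $t_1r_1-iqm$. This number is nonzero, since otherwise $t_1j=qm(t_1r_2-is)$, whereas $0<|t_1j|<m$. In either case there are $O(B^{32}L)$ possible $p$. Given $p$, the number $(qbm,pas)$ divides $t_0$ and so is $O(Yb)$. Thus $r$ lies in one class to a modulus $\gg M$, and there are $O(1)$ pairs $(r,n)$.

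Altogether there are $O(XB^{94}L^{O(1)})$ solutions. By \eqref{second}, the sum of $(\alpha(m)\beta(n)\alpha(r)\beta(s))^2$ over all solutions, bad or not, is $O(XYL^{O(1)})$. By Cauchy's inequality the bad solutions contribute $O(XY^{1/2}B^{47}L^{O(1)})$. We multiply by $|\kappa(t)|$ and sum over $t,D,D'$, which gives a factor $O(B^{10}|\cD|)$. As $Y=B^{400}$, the result is acceptable. The terms in which the second vertex is bad are symmetric.
\end{proof}

Put
$$
X_1=Y\Delta M,\qquad\Xi=\frac N{X_1},\qquad\delta=\frac5{MX_1}=\frac{5\Xi}X.
$$
A position $P=(P_1,P_2)$ has $X_1<P_1\le8X_1$, and its \emph{slope} $P_2/P_1$ lies in $[\Xi/8,2\Xi]$. A nonzero entry of $\bT$ has $|\det(P,Q)|\le5Y\Delta$, so the two slopes differ by at most $\delta$. For real $\xi$, let $\bT_\xi$ and $F_\xi$ be the restrictions of $\bT$ and $F$ to the good vertices whose slope is within $2\delta$ of $\xi$. There are no such vertices unless $\Xi/9\le\xi\le3\Xi$.

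\begin{lemma}
For every $\xi$, the matrix $\bT_\xi$ has $O(|\cD|Y^2)$ rows and norm $O(Y)$. Outside a set of $\xi$ of measure $O(\Xi Y^{-3})$, we have
$$
\|\bT_\xi\|\le L^4\Gamma^{2/3}.
$$
\end{lemma}
\begin{proof}
Let $\fB$ be any parallelogram centered at $0$, of area $\asymp Y\Delta$, which contains the positions of the vertices of $\bT_\xi$ and on which $P_1\ll X_1$. We claim that $\bT_\xi$ is a principal submatrix of $\bA(\fB,(1,0))$. Let $(m,s,D,q)$ be one of its vertices. If $q|s$, then $(m,s/q)$ satisfies \eqref{bad}. If $(Dr_1,r_2)$ is a nonzero point of $\cL_D$ in $(B^{30}/Y)\fB$, then $r_1\ll B^{30}M$, and its determinant with $P$ is $O(B^{30}\Delta)$, so \eqref{bad} holds again. Since the vertex is good, $P\not\equiv0\bmod q$ and $D$ is admissible. This proves the claim. Taking $\fB=\{|P_1|\le8X_1,\ |P_2-\xi P_1|\le80/M\}$, we obtain the first assertion from Lemma 2.3.

For the second assertion we change coordinates. Put $X_2=X_1Y^3$. For $\Xi/9\le\xi\le3\Xi$ there is a reduced fraction $c/g_1$ with
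$$
g_1\le X_2,\qquad|\xi-c/g_1|\le1/(g_1X_2),\qquad1\le c\le4\Xi g_1.
$$
The $\xi$ with $g_1\le X_1$ have measure $O(\Xi Y^{-3})$, and we discard them. For the others, choose $\left(\begin{smallmatrix}g_1&g_2\\c&c'\end{smallmatrix}\right)\in SL_2(\Z)$ with $0\le g_2<g_1$. We sort the primitive vectors $g=(g_1,g_2)$ into \emph{cells}
$$
G<g_1\le2G,\qquad\zeta\le g_2/g_1<\zeta+1/J,
$$
where $J=\lceil Y^8\Delta\rceil$, $\zeta\in\{0,1/J,\dots,1-1/J\}$, and $G\le X_2$ runs over $X_1,2X_1,4X_1,\dots$.

Write a position as $P=(g_1i+g_2j,\ ci+c'j)$, so that $j=g_1P_2-cP_1$. For a vertex of $\bT_\xi$, the point $(i,j)$ lies in
$$
\fB_{G,\zeta}=\{|i+\zeta j|\le9X_1/G,\ \ |j|\le161G/M\}.
$$
This parallelogram depends only on the cell. It has area $\asymp Y\Delta$, and $P_1\ll X_1$ on it. The change of coordinates preserves determinants, and $qD|P_1$ becomes $g\cdot(i,j)\equiv0\bmod qD$. Let $\Pi_g=\sum_q\Pi_{q,\ell_q}$, where $\ell_q$ is the kernel of $g$ modulo $q$. By the claim,
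$$
\|\bT_\xi\|^{2K}\le\Theta(g):=\tr\big(\Pi_g\bA(\fB_{G,\zeta},g)\Pi_g\big)^{2K}.
$$
Let $n(g)$ be the number of $1\le c\le4\Xi g_1$ with $cg_2\equiv-1\bmod g_1$. Integrating over the $\xi$ that were not discarded, we obtain
\begin{equation}\label{cells}
\int\|\bT_\xi\|^{2K}d\xi\le\sum_{G,\zeta}\frac2{GX_2}\sum_{g\text{ in the cell}}n(g)\Theta(g).
\end{equation}

Next we show that $g$ is equidistributed. Let $R\le x$ be square-free, and let $g_0$ be a class modulo $R$ which is nonzero modulo each prime factor of $R$. Fix $g_1$, and let $g_2$ run over the integers coprime to $g_1$ in a subinterval of $[0,g_1)$ and in one class modulo $R$. We detect that class with additive characters and complete the sum. Weil's bound for Kloosterman sums \cite[Corollary 11.12]{IK} gives, uniformly in $R$,
$$
\sum_{g_2}e(h\overline{g_2}/g_1)\ll_\epsilon(h,g_1)^{1/2}g_1^{1/2+\epsilon}.
$$
By the Erd\H{o}s--Tur\'an inequality, $\sum_{g_2}(n(g)-4\Xi)\ll_\epsilon g_1^{1/2+\epsilon}$. A cell has area $3G^2/(2J)$. By M\"obius inversion, the number of primitive $g\equiv g_0\bmod R$ in it is
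$$
\frac6{\pi^2}\cdot\frac{3G^2}{2J}\prod_{\varpi|R}(\varpi^2-1)^{-1}+O(G\log G).
$$
We have $G\ge x^{1/100}$, and $\Xi\ge1/(Y\Delta)$ because $M\le N$. It follows that
\begin{equation}\label{equi}
\sum_{\substack{g\text{ in the cell}\\g\equiv g_0\bmod R}}n(g)=\frac{36\,\Xi G^2}{\pi^2J}\Big(\prod_{\varpi|R}(\varpi^2-1)^{-1}+O(x^{-1/1000})\Big).
\end{equation}

Fix the cell and the class of $g$ modulo $W$. This fixes the local matrix. Expand $\Theta(g)$ as a sum over closed walks of length $2K$ in $\cV$. Each term is a product of entries of $\bA$, multiplied by the indicator of a condition on $g$ modulo at most $2K$ primes of $\cP$. By Lemma 2.3, the absolute values of these products add up to at most $|\cV|Y^{4K}$. We apply \eqref{equi} to each term, with $R\le W(2Y)^{2K}$, and sum over at most $R^2$ classes. The main terms give exactly the expectation in Lemma 2.4, averaged over $g$ modulo $W$. The error terms in the parentheses add up to $x^{O(\eta^2)-1/1000}$, which is $O(1)$ as $\eta$ is small. Hence \eqref{cells} gives
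$$
\int\|\bT_\xi\|^{2K}d\xi\ll\Xi\,\tau(W)Y^2\left(L^3\Gamma^{1/2}\right)^{2K}.
$$
Finally $L^{2K}\ge Y^5$, and since $K\ge3\sqrt z$,
$$
\Gamma^{K/3}\ge\prod_{\varpi|W}(1+z^{-1/2})^{\sqrt z}\ge\tau(W).
$$
The second assertion follows from Markov's inequality.
\end{proof}

We can now prove the mean square estimate. The trivial bound has $\Gamma$ in place of $\Gamma^{2/3}$.

\begin{lemma}
For $f$ as above, satisfying \eqref{hyp}, we have
$$
\sum_{k\ge1}\Big|\sum_{D\in\cD,\ D|k}\ \sum_{p\in\cP}f\Big(\frac{pk}D+1\Big)\Big|^2\ll|\cD|\,XY\,\Gamma^{2/3}L^{O(1)}.
$$
\end{lemma}
\begin{proof}
Expand the square and write $k=Eabh$. The left side becomes
$$
\sum_{D,D'}\sum_{p,q}\sum_hf(pah+1)f(qbh+1).
$$
By \eqref{shiu}, the inner sum is $O(XL^{O(1)}/(Ya))$. By \eqref{gcd}, the terms with $p=q$ and the terms with $D,D'$ not close contribute $O(|\cD|XYL^{O(1)})$. In the other terms $(pa,qb)=1$, so the inner sum runs exactly over the solutions of \eqref{eq} with $t=0$. Write $1_{t=0}=w(t)+\kappa(t)$. Lemma 2.2 and \eqref{gcd} dispose of $w$. By \eqref{form} and Lemma 2.5, it remains to bound the part of $\langle\bT F,F\rangle$ in which both vertices are good.

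In each term insert $1=(2\delta)^{-1}\int d\xi$, taken over the $\xi$ within $\delta$ of the slope of the first vertex. Both vertices then belong to $\bT_\xi$. So this part is at most
$$
\frac1{2\delta}\int\|\bT_\xi\|\,\|F_\xi\|^2d\xi
$$
in absolute value. The sums of $F^2$ and of $F^4$ over all vertices are $O(|\cD|XYL^{O(1)})$. Thus the $\xi$ with $\|\bT_\xi\|\le L^4\Gamma^{2/3}$ give the stated bound. For the other $\xi$, Lemma 2.6 and Cauchy's inequality give
$$
\frac Y\delta\left(\Xi Y^{-3}\right)^{1/2}\Big(\int\|F_\xi\|^4d\xi\Big)^{1/2}\ll\frac Y\delta\left(\delta XY^{-3}\right)^{1/2}\Big(|\cD|Y^2\delta\sum F^4\Big)^{1/2},
$$
which is $O(|\cD|XYL^{O(1)})$.
\end{proof}

\section{Proof of Theorem 1.1}
We set
$$
v=\lceil u\rceil,\qquad\sqrt z=C_1v(\log L)^2,
$$
with a large absolute constant $C_1$ to be chosen. If $C$ is large in terms of $C_1$ and $\eta$, then $z\le\eta^2L/9$, and Section 2 applies. Since $\log\Gamma\sim2\sqrt z/\log z$ and $z\le L$, we have
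\begin{equation}\label{gamma}
\Gamma\ge L^{C_1v}.
\end{equation}

We first construct a weight supported on smooth numbers. Summing over the pairs $(a,D)$ with $aD|W$, we have
$$
\sum_{aD|W}a^{-1/2}=\prod_{\varpi|W}\left(2+\varpi^{-1/2}\right)\ge\tau(W)\Gamma^{1/2}.
$$
By \eqref{rankin}, the pairs with $a>\exp(6\sqrt z)$ contribute at most $\tau(W)$. Divide $D$ and $aD$ into dyadic ranges. For one of the $O(L^2)$ pairs of ranges, say $(\Delta,2\Delta]$ and $(A\Delta,2A\Delta]$, the following holds. Let $\cD$ and $\cD'$ be the sets of divisors of $W$ in these two ranges, and put
$$
c(a)=\#\{D\in\cD:\ aD\in\cD'\}.
$$
Then $c(a)$ is supported on $A/2<a<2A$, and
\begin{equation}\label{c}
1\le A\le2e^{6\sqrt z},\qquad c(a)\le\tau(W),\qquad\sum_ac(a)\gg\tau(W)(A\Gamma)^{1/2}L^{-2}.
\end{equation}

Define $y_1$ by $AYy_1^v=x/100$, and let $\cQ$ be the set of primes in $(y_1,(1+1/v)y_1]$. We have $y_1^v=x^{1-o(1)}$, so $y_1\ge y^{1/4}>2Y$. The primes in $\cQ$ are at most $x^{1/v}\le y$, and $|\cQ|\ge y_1/L^2$ by the prime number theorem. Put
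$$
\gamma(h)=\#\{(q_1,\dots,q_v)\in\cQ^v:\ h=2q_1\cdots q_v\},\qquad\cG(n)=\sum_{aph=n,\ p\in\cP}c(a)\gamma(h).
$$
If $\cG(n)\ne0$, then $x/100<n<x/4$ and $P^+(n)\le y$. Moreover $n$ determines $a$, $p$ and $h$, so $\cG(n)\le\tau(W)v!$. By \eqref{c}, the total weight satisfies
\begin{equation}\label{mass}
\Sigma:=\sum_n\cG(n)\gg\tau(W)(A\Gamma)^{1/2}Y|\cQ|^vL^{-3}.
\end{equation}
We shall prove that
\begin{equation}\label{goal}
\sum_n\cG(n)\Lambda(n+1)\ge\Sigma.
\end{equation}
Let $U=x^{1/100}$. On integers greater than $U$, Vaughan's identity reads $\Lambda=\Lambda^\sharp+\Lambda^\flat$, where
$$
\Lambda^\sharp=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1,\qquad\Lambda^\flat=\Lambda_{>U}*(\mu_{>U}*1).
$$

We begin with $\Lambda^\flat$. Let $\alpha$ and $\beta$ be the restrictions of $\Lambda/L$ and $\mu_{>U}*1$ to dyadic ranges $(M,2M]$ and $(N,2N]$ with $M,N\ge U$. Only $O(L)$ pairs of ranges contribute, and they satisfy $x/400\le MN\le x$. To check \eqref{hyp} for $f=\alpha*\beta$, we fix all variables except the argument of $\mu$ and use \eqref{mobius}. This bounds the sum in \eqref{hyp} by
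$$
O\Big(M\sum_{l\le2N/U}d\,(N/l)^{9/10}\Big)=O\left(YXU^{-1/10}\right),
$$
which is sufficient.

Since $(h,W)=1$ whenever $\gamma(h)\neq0$, the numbers $k=D'h$ with $D'\in\cD'$ are distinct, and a divisor $D$ of $W$ divides $k$ if and only if it divides $D'$. Thus
$$
\sum_n\cG(n)f(n+1)=\sum_{D'\in\cD'}\sum_h\gamma(h)\sum_{D\in\cD,\ D|D'h}\ \sum_{p\in\cP}f\Big(\frac{pD'h}D+1\Big).
$$
We have $\sum\gamma(h)^2\le v!\,|\cQ|^v$. By Cauchy's inequality, Lemma 2.7 and \eqref{mass},
$$
\frac1{\Sigma^2}\Big|\sum_n\cG(n)f(n+1)\Big|^2\ll\frac{v!\,xL^{O(1)}}{AY|\cQ|^v\,\Gamma^{1/3}}\ll\frac{L^{3v+O(1)}}{\Gamma^{1/3}}.
$$
By \eqref{gamma}, we can fix $C_1$ so that this is $O(L^{-10})$. Hence $\sum_n\cG(n)\Lambda^\flat(n+1)=o(\Sigma)$.

We turn to $\Lambda^\sharp$. Fix $a$ and $p$, and write $\E$ for the average over $n=2apq_1\cdots q_v$ with $(q_1,\dots,q_v)\in\cQ^v$. Let $\psi(n)$ be either $1$ or $(\log n)/L$, and let $d\le U^2$. For a nonprincipal character modulo $d$, \eqref{primes} gives $|\sum_{q\in\cQ}\chi(q)|\le|\cQ|y_1^{-1/11}$. The same bound holds with the weight $(\log q)/L$. Since $\log n$ is additive, $\E\,\chi(n)\psi(n)\ll vy_1^{-v/11}\ll x^{-1/12}$. Also, the proportion of tuples with some $q_i|d$ is $O(vL/|\cQ|)=O(L^{-10})$. By orthogonality,
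$$
\E\,1_{d|n+1}\psi(n)=\frac{1_{(d,2ap)=1}}{\phi(d)}\,\E\,\psi(n)+O\Big(\frac{L^{-10}}{\phi(d)}+x^{-1/12}\Big).
$$
We insert this in the definition of $\Lambda^\sharp(n+1)$, using $\log(n+1)=\log n+O(1/x)$. With a star restricting the variables to be coprime to $2ap$, we obtain
$$
\E\,\Lambda^\sharp(n+1)=\sideset{}{^*}\sum_{d\le U}\frac{\mu(d)}{\phi(d)}(\E\log n-\log d)-\sideset{}{^*}\sum_{d,l\le U}\frac{\mu(d)\Lambda(l)}{\phi(dl)}+o(1).
$$
For $l\le U$ coprime to $2ap$, a comparison of Euler products gives
$$
\sideset{}{^*}\sum_{d\ge1}\frac{\mu(d)\phi(l)}{\phi(dl)d^s}=\frac{\mathfrak S_l(s)}{\zeta(1+s)},
$$
where $\mathfrak S_l$ is holomorphic and $O_\epsilon(x^\epsilon)$ in $\Re s\ge-1/4$. We apply Perron's formula and move the contour to $\Re s=-1/10$, as \eqref{qrh} permits. This gives
$$
\sideset{}{^*}\sum_{d\le U}\frac{\mu(d)}{\phi(dl)}\ll\frac{U^{-1/20}}{\phi(l)},\qquad-\sideset{}{^*}\sum_{d\le U}\frac{\mu(d)\log d}{\phi(d)}=\mathfrak S_1(0)+O(U^{-1/20}).
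$$
Therefore, uniformly in $a$ and $p$, we have $\E\,\Lambda^\sharp(n+1)=\mathfrak S_1(0)+o(1)$. Here
$$
\mathfrak S_1(0)=\prod_{\varpi|2ap}\frac\varpi{\varpi-1}\prod_{\varpi\nmid2ap}\Big(1-\frac1{(\varpi-1)^2}\Big)\ge2\prod_{\varpi>2}\Big(1-\frac1{(\varpi-1)^2}\Big)>1.3.
$$
Summing over $a$ and $p$ with weight $c(a)|\cQ|^v$ completes the proof of \eqref{goal}.

By \eqref{goal}, \eqref{mass} and \eqref{c}, the number of $n$ with $\cG(n)\ne0$ and $n+1$ a prime power is at least
$$
\frac{\Sigma}{\tau(W)\,v!\,L}\ge\frac x{AL^{3v+5}}\ge xe^{-7\sqrt z}.
$$
This is $x^{1-o(1)}$, so the proper prime powers are negligible. Since $\sqrt z\le2C_1u(\log L)^2$, Theorem 1.1 follows.

\section{Proof of Theorem 1.2}
We use the pigeonhole argument of \cite{E} and \cite{P}. With a small absolute constant $c>0$, put
$$
y=\frac{\log x}{(\log_2x)^4},\qquad u=\frac{c\log_2x}{(\log_3x)^4},\qquad T=y^u,\qquad k=\Big\lfloor\frac{\log x}{\log T}\Big\rfloor.
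$$
Then $\log_2T\le2\log_3x$, and so $\sqrt{\log T}\,(\log_2T)^2\le4\sqrt c\log_2x$. As $\log y\sim\log_2x$, Theorem 1.1 applies to $\pi(T,y)$ when $c$ is small. Since $u(\log_2T)^2=o(\log y)$, it gives $\pi(T,y)\ge T/y$.

Consider the products $n$ of $k$ distinct primes counted by $\pi(T,y)$. They are square-free and at most $x$, and their number is at least
$$
\Big(\frac T{yk}\Big)^k\ge\frac xT(\log x)^{-2k}\ge x^{1-3/u}.
$$
The group $(\Z/n\Z)^*$ is the product of the cyclic groups of order $p-1$ with $p|n$. Its isomorphism class is known once we know, for each prime power $q^j\le T$ with $q\le y$, how many $p|n$ have $q^j\,\|\,p-1$. The number of classes is thus at most
$$
(k+1)^{2y\log T}\le\exp\left(y(\log_2x)^3\right)\le x^{1/u}.
$$
Some class occurs for at least $x^{1-4/u}$ values of $n$. This proves Theorem 1.2.

\begin{proof}[Proof of Corollary 1.1]
Only the lower bound for squares remains. Take $R$ square-free integers up to $\sqrt x$ with a common value of $\phi$, as supplied by Theorem 1.2. Put $G=4x/R^2$. At most $\sum_{d>G}x/d^2\le R^2/2$ ordered pairs $(n_1,n_2)$ of them have $d=(n_1,n_2)>G$. Each of the other pairs gives an integer $n=n_1n_2/d^2\le x$ with
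$$
\phi(n)=\left(\phi(n_1)/\phi(d)\right)^2.
$$
A given $n$ arises from at most $G\tau(n)\le Gx^{O(1/\log_2x)}$ pairs. Hence there are at least $R^4x^{-1-O(1/\log_2x)}\ge x^{1-O((\log_3x)^4/\log_2x)}$ such $n$.
\end{proof}

\section{Heuristics}
This section compares our range with the one needed for Pomerance's conjecture. Nothing above depends on it.

The argument of Section 4 would give the conjecture if we knew that $\pi(y^u,y)\ge y^{u-o(1)}u^{-u}$ for $u=A\log y/\log_2y$, for every fixed $A$. Granville \cite{G} derives Pomerance's conjecture on the number of Carmichael numbers from the same hypothesis. Theorem 1.1 proves this inequality for $u\le c\log y/(\log_2y)^4$.

We do not expect a different choice of the set $\cD$ to close the gap. With $x=y^u$ and $u=A\log y/\log_2y$, the $y$-smooth numbers have density about $\exp(-\sqrt{(A/2)\log x\log_2x})$, and the saving in Lemma 2.7 has to compensate for this density. That saving is a power of the average over $D$ of the GCD sum $\sum_{D'\in\cD}(D,D')/\sqrt{DD'}$. The equidistribution in Lemma 2.6 appears to require $|\cD|\le x^{O(1)}$. For sets of this size, Bondarenko and Seip \cite{BS} bound the average by
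$$
\exp\left(O\left(\sqrt{\frac{\log x\log_3x}{\log_2x}}\right)\right).
$$
This suggests that the exponent $1/2$ in Theorem 1.1 is the limit of the method, although the power of $\log_2x$ may be open to improvement.

\end{document}
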